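# Propagation of Chaos through Collisions for First-Order Mean-Field Systems with Attractive Coulomb Interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ inertialess point masses on the torus which attract each other by the exact Coulomb force, with or without noise, and merge when they meet. In every dimension $d\ge2$ we show that uniformly distributed initial positions produce exactly the additive coalescent. For $d=2,3$ and smooth positive densities we prove propagation of chaos, at rate $N^{-1/2}$, towards a Smoluchowski coagulation equation coupled to the Coulomb field. In three dimensions this gives a derivation of the Newtonian aggregation equation without cut-off, up to blow-up. The Keller–Segel equation is obtained if clusters diffuse like single particles, but it is not the limit of the usual mollified particle system when the cut-off vanishes fast enough. The starting point is the next-to-nearest neighbour argument of Höfer and Schubert, applied to the time-reversed dynamics.

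## 1 Introduction

Let $g$ be the Green function of the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, so that $-\Delta g=\delta_0-1$, and let $K=\nabla g$. Self-gravitating particles at large friction, and cells attracted by a chemical which they emit, are modelled by

$$
dY_i=\frac1N\sum_{j\ne i}K(Y_i-Y_j)\,dt+\sqrt{2\nu}\,dB_i,\qquad i=1,\dots,N. \tag{1.1}
$$

Here $\nu\ge0$ and the $B_i$ are independent Brownian motions. If the initial positions are independent with law $\rho^0$, the formal limit of the empirical measure solves

$$
\partial_t\rho+\operatorname{div}\big((K*\rho)\rho\big)=\nu\Delta\rho,\qquad \rho(0)=\rho^0. \tag{1.2}
$$

For $\nu=0$ this is the Newtonian aggregation equation [BLL12]. For $\nu>0$ it is the Keller–Segel, or Smoluchowski–Poisson, equation [CRS02]. We address the problem of finding the limit of (1.1) in three dimensions, without truncating $K$.

For repulsive Coulomb forces the limit is well understood, see [Ser20] and, with noise, [LL26]. Attractive kernels less singular than Coulomb's are accessible to Hauray's method [Hau09, CCH14], which propagates a lower bound on the particle distances. Nguyen and Serfaty [NS26] treat general, possibly attractive kernels by a multiscale metric, and construct collisions in the attractive case. In the plane, the symmetrised weak form of (1.2) has a bounded kernel, and much is known about the Keller–Segel system [HaS11, FJ17, BJW23]. In three dimensions, the derivations of the Keller–Segel equation known to us use a cut-off, as in [HL17], and we know of no result for the exact attractive force that goes past the first collision.

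For independent data, the first collision occurs after a time of order $1/N$, so a rule for continuing the motion is needed. We let colliding particles merge. A *cluster* is a set $C\subset\{1,\dots,N\}$ of particles at a common position $X_C$, and clusters move by

$$
dX_C=\frac1N\sum_{C'\ne C}|C'|\,K(X_C-X_{C'})\,dt+\sqrt{2\nu_{|C|}}\,dB_C,\qquad \nu_m=\nu m^{-\gamma}, \tag{1.3}
$$

where $B_C=|C|^{-1/2}\sum_{i\in C}B_i$ and $\gamma\in[0,1]$. We will see that in three dimensions this rule, with $\gamma=1$, is the one selected by mollifying (1.1).

We show that the number densities $f_m$ of clusters of size $m$ obey, in the limit,

$$
\begin{aligned}
&\partial_tf_m+\operatorname{div}(uf_m)-\nu_m\Delta f_m=\frac m2\sum_{l=1}^{m-1}f_lf_{m-l}-f_m\sum_{l\ge1}(m+l)f_l,\\
&u=K*\rho,\qquad \rho=\sum_m mf_m,\qquad f_m(0)=\rho^0\mathbf 1_{m=1}.
\end{aligned} \tag{1.4}
$$

The right-hand side is Smoluchowski's operator with the additive kernel. The rate $m+l$ is the flux of the relative velocity into the origin, as in Langevin's theory of recombination [Lan03]. Smoluchowski equations have been derived for Brownian spheres [LN80, HR07]. Additive coagulation is known to describe a one-dimensional sticky gravitational gas [Gir01], and it has been proposed as a model of gravitational clustering [SP97]. We are not aware of an earlier derivation of a nonlinear coagulation equation from deterministic dynamics in dimension $d\ge2$.

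Our approach starts from an idea of Höfer and Schubert [HS25]. For a non-attractive kernel, they drop the mutual interaction of a close pair from the lower bound on its distance, so that only the next-to-nearest neighbour has to be controlled. Our kernel has the opposite sign. However, densities are computed along backward trajectories, and backward in time the system is non-attractive. Extended from pairs to groups, their argument shows that backward trajectories do not collide. The forward dynamics therefore leaves no holes in configuration space, and this determines the law of every collision.

For inhomogeneous data we compare the system with a Poisson process. As in the duality method of Bresch, Duerinckx and Jabin [BDJ24, DJ26], the error is tested against bounded solutions of the backward equation, so that square integrability suffices. In the presence of noise we also write $K$ as a divergence, following Jabin and Wang [JW18].

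### 1.1 Notation

- A point of $\mathbb T^d$ is identified with its representative in $[-\frac12,\frac12)^d$.
- A state is a pair $\xi=(\pi,x)$. Here $\pi$ is a partition of $\{1,\dots,N\}$, and $x$ lies in the set $\mathcal D_\pi\subset(\mathbb T^d)^\pi$ of pairwise distinct positions. We write $\langle\psi,G\rangle=\sum_\pi\int\psi(\pi,x)G(\pi,x)\,dx$.
- The process $\xi_t=(\pi(t),X(t))$ follows (1.3) until it leaves all compact subsets of $\mathcal D_\pi$. If the positions then have a limit in which exactly one pair coincides, that pair merges and the motion restarts. Otherwise the process is sent to a cemetery, where all functions vanish. This defines a strong Markov process, with semigroup $P_t$. Unless stated otherwise, $\pi(0)$ consists of singletons.
- The empirical measures are $f_{N,m}=\frac1N\sum_{C\in\pi,\,|C|=m}\delta_{X_C}$ and $\rho_N=\sum_m mf_{N,m}$.
- For a solution of (1.4) we set $n=\sum_mf_m$. We also regard $f(t)$ as a finite measure on $\mathbb N\times\mathbb T^d$, whose points are denoted by $z=(m,x)$.

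### 1.2 Statement of the main results

The gradient structure is not needed. Throughout, $K$ is smooth on $\mathbb T^d\setminus\{0\}$ and satisfies

$$
K(-x)=-K(x),\qquad |K(x)|+|x||\nabla K(x)|\le C_K|x|^{1-d},\qquad \operatorname{div}K=1-\delta_0, \tag{C}
$$

$$
x\cdot K(x)\le C_K|x|^2. \tag{NR}
$$

Condition (NR) says that $-K$ is non-attractive, up to a Lipschitz term. Both conditions hold for $\nabla g$, and in the plane also for $\nabla g+\lambda\nabla^\perp g$ with $\lambda\in\mathbb R$.

The first result is exact and holds for every $N$.

**Theorem 1.1.** *Let $d\ge2$ and let the initial positions be independent and uniform. Then the cemetery is almost surely never reached, and the following holds.*

1. *The process $\pi(t)$ is the additive coalescent, that is, the Markov chain in which each pair of blocks $C,C'$ merges at rate $(|C|+|C'|)/N$.*
2. *Given $(\pi(s))_{s\le t}$, the positions $X_C(t)$, $C\in\pi(t)$, are independent and uniform.*

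**Remark 1.2.**

(i) By absolute continuity, the dynamics is globally well defined whenever the initial positions have a joint density.

(ii) For $\nu=0$, a deterministic flow produces a Markov chain. The theory of the additive coalescent (see [Ald99]) thus applies verbatim to the cluster sizes.

(iii) The volume computation behind the theorem is an $N$-body version of the one used for a test point among fixed centres in gravitational allocation [NSV07, HPZ18].

The next statement justifies the collision rule. Let $K_\eta=K*\zeta_\eta$, where $\zeta_\eta$ is a standard nonnegative radial mollifier supported in the ball of radius $\eta$.

**Proposition 1.3.** *Let $d=3$, $K=\nabla g$ and $\gamma=1$. Fix $N$ and initial positions with a joint density. Let $Y^\eta$ solve (1.1) with $K_\eta$ in place of $K$, and let $Y_i$ be the position of the cluster containing $i$ in (1.3). Then $Y^\eta\to Y$ in probability as $\eta\to0$, locally uniformly in time.*

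From now on, $\rho^0$ is a smooth positive probability density. We call a solution of (1.4) *regular on $[0,T]$* if each $f_m$ belongs to $C^{1,2}([0,T]\times\mathbb T^d)$ and is positive for $t>0$, and if for some $A<\infty$

$$
\sum_m m^4f_m\le A,\qquad |\nabla f_m|\le Amf_m. \tag{1.5}
$$

If $\nu=0$, we also require $\nabla\log f_m=m\alpha$ for a vector field $\alpha$ that is Lipschitz in $x$, uniformly in $t$.

**Proposition 1.4.** *A regular solution exists on $[0,T]$ in each of the following cases.*

1. *$\nu=0$ or $\gamma=0$, and (1.2) has a smooth solution on $[0,T]$. In this case $\sum_m mf_m$ is that solution.*
2. *$\nu>0$ and $(1-e^{-T})\|\rho^0\|_\infty<1/e$.*

Let $\Pi^N_t$ be the law of a Poisson process on $\mathbb N\times\mathbb T^d$ with intensity $Nf(t)$, conditioned on the sizes summing to $N$. We view it as a law on states by distributing the labels $1,\dots,N$ uniformly at random.

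**Theorem 1.5.** *Let $d\in\{2,3\}$, let $f$ be regular on $[0,T]$, and let the initial positions be independent with law $\rho^0$. Then, for all times $t_N\in[0,T]$ and measurable sets of states $A_N$,*

$$
\Pi^N_{t_N}(A_N)\to0\quad\Longrightarrow\quad\mathbb P(\xi_{t_N}\in A_N)\to0. \tag{1.6}
$$

*Moreover,*

$$
\lim_{L\to\infty}\limsup_{N\to\infty}\sup_{t\le T}\ \mathbb P\Big(\sum_m m\,\|f_{N,m}(t)-f_m(t)\|_{H^{-2}}>LN^{-1/2}\Big)=0. \tag{1.7}
$$

This answers the question raised at the beginning.

**Corollary 1.6.** *Let $d=3$ and $K=\nabla g$.*

1. *If $\nu=0$ or $\gamma=0$, then $\rho_N(t)$ converges in probability to the solution of (1.2), at rate $N^{-1/2}$ in $H^{-2}$, for as long as this solution is smooth.*
2. *Let $\nu>0$, let $\rho^0$ be non-constant, and let $T$ be as in Proposition 1.4(2). There are $\bar\eta_N>0$ such that, whenever $0<\eta_N\le\bar\eta_N$, the empirical measure of $Y^{\eta_N}(t)$ converges weakly in probability for every $t\le T$. The limit is given by (1.4) with $\gamma=1$, and it does not solve (1.2) on any interval $[0,t_0]$ with $t_0>0$.*

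**Remark 1.7.**

(i) The rate $N^{-1/2}$ cannot be improved, even at $t=0$. By exchangeability, (1.7) implies that any fixed number of the original particles are asymptotically independent with law $\rho(t)$.

(ii) For $\nu=0$ one has $\dot\rho=\rho(\rho-1)$ along characteristics. The blow-up time is $-\log(1-1/\|\rho^0\|_\infty)$, cf. [BLL12]. We make no claim beyond blow-up.

(iii) The restriction $d\le3$ in Theorem 1.5 comes from the square integrability of $|x|^{2-d}$. We do not treat inhomogeneous data for $d\ge4$, or the whole space.

Section 2 contains the proofs of Theorem 1.1 and Proposition 1.3. The remaining statements are proved in Section 3.

## 2 Proof of the results at fixed $N$

### 2.1 Control of the reversed dynamics

Fix a partition with $\kappa+1$ blocks, of sizes $m_1,\dots,m_{\kappa+1}$, and write $\mathcal D=\mathcal D_\pi$. Set

$$
b_i(x)=\frac1N\sum_{j\ne i}m_jK(x_i-x_j),\qquad \Delta_\nu=\sum_i\nu_{m_i}\Delta_{x_i}.
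$$

The field $b$ is integrable, and smooth on $\mathcal D$. Let $\sigma_{ij}$ be the uniform probability measure on $\{x_i=x_j\}$. Since $\sum_i m_i=N$, condition (C) gives

$$
\operatorname{div}b=\kappa-\sum_{i<j}\frac{m_i+m_j}N\,\sigma_{ij} \tag{2.1}
$$

in the sense of distributions.

Let $X$ and $\hat X$ be the processes with generators $\Delta_\nu+b\cdot\nabla$ and $\Delta_\nu-b\cdot\nabla$. Let $\tau$ and $\hat\tau$ be their lifetimes in $\mathcal D$. For measurable $\varphi,\psi\ge0$,

$$
\int\psi(x)\,\mathbb E_x[\varphi(X_t);t<\tau]\,dx=e^{-\kappa t}\int\varphi(x)\,\mathbb E_x[\psi(\hat X_t);t<\hat\tau]\,dx. \tag{2.2}
$$

For $\nu=0$ this is Liouville's formula. For $\nu>0$, the Dirichlet realisations of $\Delta_\nu+b\cdot\nabla$ and $\Delta_\nu-b\cdot\nabla-\kappa$ on a smooth relatively compact subdomain of $\mathcal D$ are adjoint. Exhausting $\mathcal D$ gives (2.2).

The following lemma adapts Step 3 in the proof of [HS25, Theorem 1.1].

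**Lemma 2.1.** *For almost every $x$, we have $\mathbb P_x(\hat\tau=\infty)=1$.*

**Proof.** **Step 1:** *Reduction to an isolated group.* Taking $\varphi=1$ and $\psi=|b|$ in (2.2) yields

$$
\int\mathbb E_x[|b(\hat X_t)|;t<\hat\tau]\,dx\le e^{\kappa t}\|b\|_1. \tag{2.3}
$$

Hence, for almost every $x$ and almost surely on $\{\hat\tau<\infty\}$, the drift is integrable up to $\hat\tau$. The positions then have a limit, which lies outside $\mathcal D$.

Let $I$, with $|I|\ge2$, be a maximal set of indices with a common limit. There are rationals $t_0<\hat\tau$ and $\delta\in(0,\frac14)$ such that, during $[t_0,\hat\tau)$, the group $I$ has diameter less than $\delta$ and distance more than $2\delta$ from all other points. Let $U\subset\mathcal D$ be the open set of configurations with these two properties. On $U$ we lift the group to $\mathbb R^d$ and define

$$
m_I=\sum_{i\in I}m_i,\qquad \bar x=\frac1{m_I}\sum_{i\in I}m_ix_i,\qquad R=\sum_{i\in I}m_i|x_i-\bar x|^2.
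$$

There are countably many choices of $(I,t_0,\delta)$. It therefore suffices to show that $R(\hat X)$ almost surely does not tend to zero in finite time while $\hat X$ remains in $U$.

**Step 2:** *Only the nearest point outside the group matters.* We have $\nabla_iR=2m_i(x_i-\bar x)$ for $i\in I$. Since $K$ is odd and $\sum_{i\in I}m_i(x_i-\bar x)=0$,

$$
\begin{aligned}
b\cdot\nabla R={}&\frac1N\sum_{i\ne j\in I}m_im_j\,(x_i-x_j)\cdot K(x_i-x_j)\\
&+\frac2N\sum_{i\in I,\ l\notin I}m_im_l\,(x_i-\bar x)\cdot\big(K(x_i-x_l)-K(\bar x-x_l)\big).
\end{aligned} \tag{2.4}
$$

By (NR), the first sum is at most $2C_KR$, however close the points of the group are. By (C), the second is at most $2C_K\delta^{-d}R$. Thus $-b\cdot\nabla\log R\ge-C_\delta$ on $U$.

**Step 3:** *Conclusion.* The Cauchy–Schwarz inequality, applied to the points of $I\setminus\{i\}$, gives $m_i|x_i-\bar x|^2\le(1-m_i/m_I)R$. As $d\ge2$,

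$$
|\nabla_iR|^2\le4m_i\Big(1-\frac{m_i}{m_I}\Big)R\le 2d\,m_i\Big(1-\frac{m_i}{m_I}\Big)R=R\,\Delta_iR.
$$

Therefore $\Delta_\nu\log R\ge0$. While $\hat X$ is in $U$, the process $-\log R(\hat X_t)-C_\delta t$ is a continuous local supermartingale. It is bounded below on bounded time intervals, so it cannot tend to $+\infty$ in finite time. ∎

### 2.2 Main proof

**Lemma 2.2.** *Let $\kappa\ge1$ and let $X_0$ be uniform. Then $X_\tau=\lim_{t\uparrow\tau}X_t$ exists almost surely, and*

$$
\mathbb P(X_t\in dx,\ t<\tau)=e^{-\kappa t}\,dx, \tag{2.5}
$$

$$
\mathbb P(\tau\in dt,\ X_\tau\in dx)=e^{-\kappa t}\,dt\sum_{i<j}\frac{m_i+m_j}N\,\sigma_{ij}(dx). \tag{2.6}
$$

**Proof.** Formula (2.5) follows from (2.2) with $\psi=1$ and Lemma 2.1. It implies that $\tau<\infty$ almost surely and that $\mathbb E\int_0^\tau|b(X_t)|\,dt=\|b\|_1/\kappa$. Hence $X_\tau$ exists.

Let $\varphi\in C_c^\infty([0,\infty)\times(\mathbb T^d)^{\kappa+1})$. By Itô's formula and (2.5),

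$$
\begin{aligned}
\mathbb E\varphi(\tau,X_\tau)&=\int\varphi(0,x)\,dx+\int_0^\infty e^{-\kappa t}\int(\partial_t+b\cdot\nabla+\Delta_\nu)\varphi\,dx\,dt\\
&=\int_0^\infty e^{-\kappa t}\int(\kappa\varphi+b\cdot\nabla\varphi)\,dx\,dt.
\end{aligned}
$$

Inserting (2.1) proves (2.6). ∎

**Proof of Theorem 1.1.** Under $\sigma_{ij}$, almost surely no pair other than $\{i,j\}$ coincides. Moreover, $\sum_{i<j}(m_i+m_j)/N=\kappa$. By (2.6), the first collision therefore has the holding time and the jump distribution of the additive coalescent.

Given the collision time and the colliding pair, the new positions are independent and uniform. Given that no collision has occurred by time $t$, the same is true of $X_t$, by (2.5). Both assertions follow from the strong Markov property, by induction over the $N-1$ collisions. ∎

### 2.3 Removal of the cut-off

**Proof of Proposition 1.3.** Fix $T$. Constants may depend on $N$, $\nu$ and $T$. Near the origin, $K(x)+x/(4\pi|x|^3)$ is smooth and odd. Newton's theorem gives, for small $\eta$ and $|x|\le\frac14$,

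$$
x\cdot K_\eta(x)\le C|x|^2-\frac1{4\pi|x|}\mathbf 1_{|x|\ge\eta}. \tag{2.7}
$$

**Step 1:** *Small isolated groups stay small.* Fix a partition, a stopping time $\theta$ and $\delta>0$, and let $r>0$ be small in terms of $\delta$. Let $D(t)$ be the largest diameter of a block in the configuration $Y^\eta(t)$. Let $\theta'$ be the first time after $\theta$ at which $D\ge r$ or two barycentres of blocks are within distance $\delta$.

For each block consider the function $R$ from Lemma 2.1, with unit masses. It is comparable to the squared diameter of the block. By (2.4) and (2.7), its drift on $[\theta,\theta')$ is at most

$$
C_\delta-cR^{-1/2}\mathbf 1_{\{\text{diameter}\ \ge\ \eta\}}.
$$

Its quadratic variation grows at rate $8\nu R$. For small $r$, the drift of $R^2$ is therefore at most $C_\delta\eta^2$. Optional stopping yields

$$
\mathbb P\big(\theta'\le T,\ D(\theta')\ge r\mid\mathcal F_\theta\big)\le C_\delta r^{-4}\big(D(\theta)^4+\eta^2\big). \tag{2.8}
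$$

Internal forces cancel in the barycentres. On $[\theta,\theta')$ these therefore solve (1.3) with $\gamma=1$, up to an error of at most $C_\delta(r+\eta)$ in the drift.

**Step 2:** *Between collisions.* Let $\theta$ be zero or a collision time of $Y$, and let $\tau$ be the next collision time. Suppose that $Y^\eta(\theta)-Y(\theta)\to0$ in probability on $\{\theta<T\}$. Let $\tau_\varepsilon\ge\theta$ be the first time at which two clusters of $Y$ are within distance $\varepsilon$.

Apply Step 1 to $\pi(\theta)$ with $\delta=\varepsilon/2$. The noise is additive, so Gronwall's inequality shows that, up to $\theta'\wedge\tau_\varepsilon\wedge T$, the barycentres differ from the cluster positions by at most

$$
C_\varepsilon\big(|Y^\eta(\theta)-Y(\theta)|+r+\eta\big).
$$

When this is less than $\varepsilon/4$, the barycentres stay more than $\delta$ apart. Using (2.8), and letting first $\eta\to0$ and then $r\to0$, we obtain uniform convergence in probability on $[\theta,\tau_\varepsilon\wedge T]$.

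**Step 3:** *Across a collision.* On $\{\tau>T\}$ we have $\tau_\varepsilon>T$ for small $\varepsilon$, so Step 2 suffices. On $\{\tau\le T\}$ we have $\tau_\varepsilon\uparrow\tau$, and exactly one pair meets at $\tau$ by Remark 1.2(i).

Let $\pi'$ be obtained by merging a closest pair at time $\tau_\varepsilon$. Its blocks are $4\delta$ apart in $Y(\tau_\varepsilon)$, outside an event whose probability vanishes as first $\varepsilon\to0$ and then $\delta\to0$. Apply Step 1 to $\pi'$ at time $\tau_\varepsilon$. By Step 2, $D(\tau_\varepsilon)\le2\varepsilon$ with probability tending to one as $\eta\to0$.

During $[\tau_\varepsilon,\tau\wedge\theta']$, the barycentres move by at most $C_\delta(\tau-\tau_\varepsilon)$ plus a multiple of the oscillation of the Brownian motions on $[\tau_\varepsilon,\tau]$. This tends to zero with $\varepsilon$, uniformly in $\eta$, and so does the oscillation of $Y$. Using (2.8) and letting $\eta,\varepsilon,r,\delta\to0$ in this order, we obtain convergence on $[\theta,\tau\wedge T]$. Induction over the collisions finishes the proof. ∎

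## 3 Proof of the mean-field result

### 3.1 Regular solutions

For a regular solution, integrating and summing (1.4) gives $\int\rho=1$ and $\frac d{dt}\int n=-\int n\rho$. When $\int\rho=1$ we have $\operatorname{div}u=1-\rho$, and (1.4) is equivalent to

$$
\mathcal L_mf_m:=(\partial_t+u\cdot\nabla-\nu_m\Delta+1+mn)f_m=\frac m2\sum_{l=1}^{m-1}f_lf_{m-l}. \tag{3.1}
$$

We write $\sigma=1-e^{-t}$ and $c_m=m^{m-1}/m!$. These numbers satisfy the classical identity $(m-1)c_m=\frac m2\sum_lc_lc_{m-l}$.

**Proof of Proposition 1.4.** **Step 1:** *Gradient bound.* For given smooth $u$ and $n$, (3.1) is a triangular system of linear equations. Its solutions are smooth, and positive for $t>0$. Let

$$
A'=\|\nabla u\|_\infty A+\|\nabla n\|_\infty,\qquad A(0)=\|\nabla\log\rho^0\|_\infty. \tag{3.2}
$$

We claim that $|\nabla f_m|\le mAf_m$. If this holds for all smaller indices, the gradient of the right-hand side of (3.1) is bounded by $mA\,\mathcal L_mf_m$. Differentiating (3.1) and using Kato's inequality, we get

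$$
\mathcal L_m\big(|\nabla f_m|-mAf_m\big)\le\|\nabla u\|_\infty\big(|\nabla f_m|-mAf_m\big).
$$

The maximum principle proves the claim.

**Step 2:** *The first case.* Let $\rho$ be the smooth solution of (1.2). Set $u=K*\rho$ and $\mathcal L=\partial_t+u\cdot\nabla-\nu\Delta+1$, so that $\mathcal L\rho=\rho^2$. Define $n$ by $\mathcal Ln=0$ and $n(0)=\rho^0$, and solve (3.1).

The truncated moments $\mu_p=\sum_{m\le M}m^pf_m$ satisfy

$$
\mathcal L\mu_p=(\mu_0-n)\mu_{p+1}+\frac12\sum_{j=1}^p\binom{p+1}j\mu_j\mu_{p+1-j}-\frac12\sum_{l,l'\le M<l+l'}(l+l')^{p+1}f_lf_{l'}.
$$

The last term is nonpositive. The maximum principle gives $\mu_0\le n$, and then $\mu_1\le\rho$. For $p\ge2$ the resulting inequality is linear in $\mu_p$, so all moments are bounded uniformly in $M$.

It follows that the last term is $O(1/M)$. The equations for $p=0,1$ now give $\mu_0\to n$ and $\mu_1\to\rho$. Thus $f$ solves (1.4) and satisfies (1.5).

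If $\nu=0$, let $\partial_tw+u\cdot\nabla w=0$ and $w(0)=\rho^0$. Then $n=e^{-t}w$ and

$$
f_m=e^{-t}c_m\sigma^{m-1}\big(we^{-\sigma w}\big)^m.
$$

Hence $\nabla\log f_m=m\nabla(\log w-\sigma w)$, as required.

**Step 3:** *The second case.* Consider (3.1) for $m\le M$, with $\rho=\sum_{m\le M}mf_m$, $n=\sum_{m\le M}f_m$ and $u=K*\rho$. This semilinear parabolic system has a smooth nonnegative solution as long as its $C^1$ norm stays bounded. Dropping the term $mnf_m$ and comparing inductively gives

$$
f_m\le e^{-t}c_m\sigma^{m-1}\|\rho^0\|_\infty^m. \tag{3.3}
$$

Since $c_m\le e^m$, this bound decays geometrically in $m$, uniformly on $[0,T]$. By Step 1, $\|\nabla n\|_\infty+\|\nabla\rho\|_\infty\le CA$.

Splitting $K$ smoothly at radius $r\le\frac14$ yields

$$
\|\nabla u\|_\infty\le Cr\|\nabla\rho\|_\infty+C\|\rho\|_\infty\log(1/r).
$$

So (3.2) implies $A'\le CA\log(e+A)$. The solution therefore exists on $[0,T]$, with $A$ bounded independently of $M$.

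Each $f_m$ is now Lipschitz in $x$ and solves a heat equation with bounded source, with bounds decaying geometrically in $m$. Hence $u$ and $n$ are Hölder continuous in $(t,x)$, uniformly in $M$. By Schauder's estimates, a subsequence converges in $C^{1,2}$ for each $m$. The limit satisfies (3.1), (3.3) and (1.5), and is positive for $t>0$.

Finally, multiplying (3.1) by $m$, summing and integrating shows that $\bar\rho=\int\rho$ solves $\bar\rho'=\bar\rho^2-\bar\rho$. Thus $\bar\rho=1$, and (1.4) holds. ∎

### 3.2 Preliminary probabilistic estimates

We first need a Duhamel formula that includes collisions. Let $G_t(\pi,x)$ be of class $C^{1,2}$ on $[0,T]\times(\mathbb T^d)^\pi$ for every $\pi$. With the notation of Section 2.1, define

$$
\Sigma=(\partial_t+b\cdot\nabla+\kappa-\Delta_\nu)G,\qquad
\mathcal R(\pi,x)=\Sigma(\pi,x)-\sum_{C\in\pi}\frac{|C|}N\sum_{C=C'\sqcup C''}G(\pi^{C',C''},x).
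$$

The inner sum runs over unordered splittings into nonempty sets. In $\pi^{C',C''}$, the block $C$ is replaced by $C'$ and $C''$, both placed at $x_C$.

**Lemma 3.1.** *For bounded measurable $\psi$ and $0\le s\le t\le T$,*

$$
\langle\psi,G_t\rangle=\langle P_{t-s}\psi,G_s\rangle+\int_s^t\langle P_{t-r}\psi,\mathcal R_r\rangle\,dr. \tag{3.4}
$$

**Proof.** Set $\Psi_r=P_{t-r}\psi$, and fix $\pi$ and $[r,r+h]\subset[s,t]$. By Lemma 2.1, (2.3) and Itô's formula, for almost every $y$,

$$
G_{r+h}(y)=e^{-\kappa h}\mathbb E_yG_r(\hat X_h)+\int_0^he^{-\kappa q}\,\mathbb E_y\Sigma_{r+h-q}(\hat X_q)\,dq.
$$

Multiply by $\Psi_{r+h}(\pi,y)$, integrate, and apply (2.2). The strong Markov property gives

$$
\mathbb E_x[\Psi_{r+h}(\pi,X_q);q<\tau]=\Psi_{r+h-q}(\pi,x)-\mathbb E_x[\Psi_{r+h-q+\tau}(\xi_\tau);\tau\le q].
$$

Moreover, $|\Sigma|\le C(1+|b|)$, and by dominated convergence

$$
\omega(h):=\int(1+|b(x)|)\,\mathbb P_x(\tau\le h)\,dx\to0\qquad\text{as }h\to0.
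$$

Writing $\mathbb E$ for the expectation with uniform $X_0$, we obtain

$$
\int\Psi_{r+h}G_{r+h}-\int\Psi_rG_r=\int_r^{r+h}\!\!\int\Psi_q\Sigma_q\,dx\,dq-\mathbb E[G_r(X_0)\Psi_{r+\tau}(\xi_\tau);\tau\le h]+O(h\omega(h)).
$$

By (2.5) and the Markov property, $\mathbb E[\int_0^\tau|b(X_q)|\,dq;\tau\le h]\le h\omega(h)$. By Hölder's inequality and $\mathbb P(\tau\le h)\le\kappa h$, the noise contributes $O(h^{5/4})$ to $\mathbb E[|X_\tau-X_0|;\tau\le h]$. We may therefore replace $G_r(X_0)$ by $G_{r+\tau}(X_\tau)$ at a cost $o(h)$. By (2.6), the expectation then equals

$$
\sum_{i<j}\frac{m_i+m_j}N\int_r^{r+h}\!\!\int\Psi_q(\pi_{ij},\cdot)\,G_q(\pi,\cdot)\,d\sigma_{ij}\,dq+o(h),
$$

where $\pi_{ij}$ is the merged partition.

All errors are uniform in $r$. Sum over $\pi$ and regroup the collision terms according to $\pi_{ij}$. Summing over a subdivision of $[s,t]$ and letting $h\to0$ gives (3.4). ∎

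Next, let $\lambda$ be a finite non-atomic measure, and let $\mathcal P$ be a Poisson process with intensity $N\lambda$. For $h\in L^1(\lambda\otimes\lambda)$ define

$$
I_N(h)=\frac1N\sum_{z\ne z'\in\mathcal P}h(z,z')-\sum_{z\in\mathcal P}\int\big(h(z,z')+h(z',z)\big)\lambda(dz')+N\iint h\,d\lambda\,d\lambda,
$$

$$
J_N(h)=\sum_{z'\in\mathcal P}\Big|\frac1N\sum_{z\in\mathcal P\setminus\{z'\}}h(z,z')-\int h(z,z')\lambda(dz)\Big|^2.
$$

The first expression depends only on the symmetric part of $h$. In the second, $h$ may be vector valued. The isometry for Poisson integrals and the Mecke formula [LP17, Chapters 4 and 12] give

$$
\mathbb EI_N(h)^2\le2\|h\|_2^2,\qquad \mathbb EJ_N(h)=\|h\|_2^2. \tag{3.5}
$$

**Lemma 3.2.** *There is a universal constant $C$ such that, for $\|h\|_2\le1$ and $L\ge0$,*

$$
\limsup_{N\to\infty}\mathbb E(|I_N(h)|-L)_+\le Ce^{-L/8},\qquad \limsup_{N\to\infty}\mathbb E(J_N(h)-L)_+\le Ce^{-L/8}.
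$$

**Proof.** Suppose first that $h=\sum_{k,l}h_{kl}\mathbf 1_{E_k}\otimes\mathbf 1_{E_l}$ for a finite partition $(E_k)$. With $Z_k=N^{-1/2}(\mathcal P(E_k)-N\lambda(E_k))$,

$$
I_N=\sum_{k,l}h_{kl}Z_kZ_l-\sum_kh_{kk}\frac{\mathcal P(E_k)}N,\qquad
J_N=\sum_l\frac{\mathcal P(E_l)}N\Big|\sum_kh_{kl}Z_k-\frac{h_{ll}}{\sqrt N}\Big|^2.
$$

These variables are bounded in $L^2$. By the central limit theorem and diagonalisation, they converge in law to $\sum_i\alpha_i(\chi_i^2-1)$ and $\sum_i\beta_i\chi_i^2$ respectively. Here the $\chi_i$ are independent standard Gaussians, $\sum\alpha_i^2\le1$, $\beta_i\ge0$ and $\sum\beta_i\le1$. Since $\mathbb Ee^{s(\chi_i^2-1)}\le e^{2s^2}$ for $|s|\le\frac14$, both bounds follow, even with $e^{-L/4}$.

A general $h$ is an $L^2$ limit of such step functions $h'$ with $\|h'\|_2\le1$. We conclude by (3.5), the linearity of $I_N$, and the inequality $J_N(h)\le2J_N(h')+2J_N(h-h')$. ∎

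Now let $f$ be regular and take $\lambda=f(t)$. Our reference density is

$$
G_t(\pi,x)=\frac{e^{N-N\int n(t)}}{N^N}\prod_{C\in\pi}N\,|C|!\,f_{|C|}(t,x_C). \tag{3.6}
$$

Thus $G_0$ is the initial law of the particle system.

Let $M$ be the sum of the sizes in $\mathcal P$. A configuration with $M=N$ has $N!/\prod_im_i!$ labellings. Therefore, for functions $F$ of the unlabelled state,

$$
\langle F,G_t\rangle=\frac{N!\,e^N}{N^N}\,\mathbb E[F(\mathcal P);M=N], \tag{3.7}
$$

and $G_t$ is a multiple of $\Pi^N_t$.

Colour the points of $\mathcal P$ independently and uniformly with three colours. The number of points of size one in a given colour is Poisson with mean $\frac N3\int f_1\ge cN$. It is independent of the rest of the configuration, and takes any given value with probability at most $CN^{-1/2}$. By Stirling's formula, if $F\ge0$ depends on at most two of the colours, then

$$
\frac{N!\,e^N}{N^N}\,\mathbb E[F;M=N]\le C\,\mathbb EF, \tag{3.8}
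$$

uniformly in $t\le T$. Taking $F=1$ gives $G_t\le C\,\Pi^N_t$.

**Lemma 3.3.** *Let $h_t$ and $\tilde h_t$ be bounded in $L^2(f(t)\otimes f(t))$, uniformly in $t\in(0,T]$. Set $V_t=|I_N(h_t)|+J_N(\tilde h_t)$. There is $C_0<\infty$ such that, for all $t\in(0,T]$ and $L\ge0$,*

$$
\langle V_t,G_t\rangle\le C_0,\qquad \limsup_{N\to\infty}\langle(V_t-L)_+,G_t\rangle\le C_0e^{-L/C_0}.
$$

**Proof.** Let $h^{ij}$ be the restriction of $h_t$ to pairs of colours $(i,j)$, and define $\tilde h^{ij}$ likewise. Then

$$
V_t\le\sum_{i,j=1}^3\big(|I_N(h^{ij})|+3J_N(\tilde h^{ij})\big).
$$

Each of these $18$ terms $F_k$ depends on at most two colours, and $(V_t-L)_+\le\sum_k(F_k-L/18)_+$. Apply (3.7) and (3.8), followed by (3.5) and Lemma 3.2 for the coloured process. ∎

### 3.3 Proof of Theorem 1.5

**Step 1:** *The residual of the reference density.* For $t>0$ set

$$
a(z)=\nabla\log f_m(t,x),\qquad k(z,z')=m'\big(K(x-x')\cdot a(z)+1\big).
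$$

We claim that the residual of (3.6) is

$$
\mathcal R_t=I_N(k)\,G_t. \tag{3.9}
$$

A block of size $m$ has $\binom ml$ subsets of size $l$. Its contribution to the splitting term in $\mathcal R/G$ is therefore $-\frac m2\sum_lf_lf_{m-l}/f_m$. Using (3.1), $\kappa=\frac1N\sum_{i\ne j}m_j$ and $\frac d{dt}\int n=-\int n\rho$, we find

$$
\frac{\mathcal R}G=\frac1N\sum_{i\ne j}k(z_i,z_j)-\sum_i\big(u(x_i)\cdot a(z_i)+1+m_in(x_i)\big)+N\int n\rho.
$$

On the other hand, $\int\rho=1$ and $\operatorname{div}K=1-\delta_0$ give

$$
\int k(z,z')f(dz')=u(x)\cdot a(z)+1,\qquad \int k(z,z')f(dz)=m'n(x'),\qquad \iint k\,df\,df=\int n\rho.
$$

This proves (3.9).

Fix $t_N$ and $A_N$. For $t\le t_N$ let

$$
\Phi_t=P_{t_N-t}\mathbf 1_{A_N},\qquad p_N(t)=\langle\Phi_t^2,G_t\rangle.
$$

In Steps 2 and 3 we show that, for some $V$ as in Lemma 3.3,

$$
p_N(s)\le p_N(t)+\int_s^t\langle\Phi_r^2V_r,G_r\rangle\,dr\qquad\text{for }0\le s\le t\le t_N. \tag{3.10}
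$$

**Step 2:** *The case $\nu=0$.* Here $\Phi^2=\Phi$, so (3.4) and (3.9) give (3.10) with $V=|I_N(k)|$. Since $a(z)=m\alpha(x)$ and $K$ is odd, the symmetric part of $k$ is

$$
\tfrac12\,mm'\,K(x-x')\cdot\big(\alpha(x)-\alpha(x')\big)+\tfrac12(m+m').
$$

The leading singularity of a close pair has cancelled. What remains is bounded by $Cmm'|x-x'|^{2-d}$. By (1.5) and $d\le3$, it is bounded in $L^2(f\otimes f)$.

**Step 3:** *The case $\nu>0$.* For $t<t_N$, the bounded function $\Phi_t(\pi,x)$ is space-time harmonic for a nondegenerate diffusion with smooth coefficients on $\mathcal D_\pi$. It is therefore smooth there. Set $\Gamma_t=2\sum_i\nu_{m_i}|\nabla_i\Phi_t|^2$.

For any starting state, $\Phi_t(\xi_t)$ is a bounded martingale in a Brownian filtration, so it has a continuous version. Between the finitely many collision times, Itô's formula shows that its bracket grows at rate $\Gamma_t(\xi_t)$. Hence

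$$
P_{t-r}\Phi_t^2=\Phi_r^2+\int_r^tP_{q-r}\Gamma_q\,dq.
$$

The last integral is at most $1$, so we may insert this identity into (3.4) and use Fubini's theorem. Applying (3.4) once more, to $\min(\Gamma_q,L)$ with $L\to\infty$, yields

$$
p_N(t)-p_N(s)=\int_s^t\big\langle\Gamma_r+\Phi_r^2I_N(k),\,G_r\big\rangle\,dr. \tag{3.11}
$$

Define a matrix field $Q$ by $Q_{ij}=-\partial_ig*K_j$. Since $K$ has mean zero, $\sum_i\partial_iQ_{ij}=K_j$. For $d\le3$, both $\nabla g$ and $K$ belong to $L^{4/3}$, so $Q\in L^2$ by Young's inequality. Put

$$
\beta(z,z')=-m'Q(x-x')a(z),\qquad h(z,z')=m'-a(z')\cdot\beta(z,z').
$$

Then $k=h+(\operatorname{div}_{x'}+a(z')\cdot)\beta$, and the second summand integrates to zero against $f(dz')$. Consequently

$$
I_N(k)G=I_N(h)G+\sum_j\operatorname{div}_{x_j}(E_jG),\qquad
E_j=\frac1N\sum_{i\ne j}\beta(z_i,z_j)-\int\beta(z,z_j)f(dz).
$$

We now integrate by parts in $x_j$. To justify this, note that $G_r$ is bounded below for $r>0$, so (3.11) gives $\nabla\Phi_r\in L^2$ for almost every $r$. For almost every choice of the other positions, $x_j\mapsto\Phi_r^2$ is then bounded, smooth off a finite set, and has a square integrable gradient. It thus belongs to $H^1\cap L^\infty$. The field $E_jG$ is in $L^2$ and has divergence in $L^1$. By mollification,

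$$
\Big|\int\Phi^2\operatorname{div}_{x_j}(E_jG)\Big|=\Big|\int2\Phi\,\nabla_j\Phi\cdot E_j\,G\Big|\le\int\Big(2\nu_{m_j}|\nabla_j\Phi|^2+\frac{\Phi^2|E_j|^2}{2\nu_{m_j}}\Big)G.
$$

The gradient terms are absorbed by $\Gamma$ in (3.11). This gives (3.10) with

$$
V=|I_N(h)|+J_N(\tilde h),\qquad \tilde h=\beta/\sqrt{\nu_{m'}}.
$$

Both kernels are bounded by $Cm\,m'^2(1+|Q(x-x')|)$. By (1.5), they are bounded in $L^2(f\otimes f)$.

**Step 4:** *Propagation of rare events.* Assume that $p_N(t_N)=\langle\mathbf 1_{A_N},G_{t_N}\rangle\to0$. Since $\Phi^2V\le L\Phi^2+(V-L)_+$, inequality (3.10) and Gronwall's lemma give

$$
p_N(s)\le e^{L(t-s)}\Big(p_N(t)+\int_0^T\langle(V_r-L)_+,G_r\rangle\,dr\Big).
$$

Divide $[0,t_N]$ into $\lceil2C_0T\rceil$ equal intervals, with $C_0$ from Lemma 3.3. Suppose that $p_N\to0$ at the right endpoint of one of them. By that lemma and Fatou's lemma, at the left endpoint we have

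$$
\limsup_{N\to\infty}p_N\le TC_0e^{-L/(2C_0)}.
$$

As $L$ is arbitrary, $p_N\to0$ there too. After finitely many steps, $p_N(0)\to0$. Finally,

$$
\mathbb P(\xi_{t_N}\in A_N)=\langle\Phi_0,G_0\rangle\le p_N(0)^{1/2}\to0.
$$

Since $G_t\le C\,\Pi^N_t$, this proves (1.6).

**Step 5:** *The rate.* Let $S_t$ be the sum appearing in (1.7), regarded as a function of the state. It is at most the sum of three analogous expressions, each comparing one colour with $f/3$. Dirac masses belong to $H^{-2}$ for $d\le3$. The variance formula for Poisson sums, (3.7), (3.8) and (1.5) give

$$
\langle S_t,G_t\rangle\le\frac C{\sqrt N}\sum_mm\Big(\int f_m\Big)^{1/2}\le\frac C{\sqrt N}.
$$

If (1.7) failed, then along a subsequence there would be $L_N\to\infty$ and $t_N\le T$ such that $\mathbb P(S_{t_N}>L_NN^{-1/2})$ stays bounded away from zero. These events have $G_{t_N}$-measure at most $C/L_N$, which contradicts Step 4. ∎

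**Proof of Corollary 1.6.** The first assertion follows from (1.7) and Proposition 1.4(1).

For the second, use Proposition 1.3 to choose $\bar\eta_N$ such that

$$
\mathbb P\Big(\max_i\sup_{t\le T}|Y_i^\eta(t)-Y_i(t)|>\frac1N\Big)\le\frac1N\qquad\text{for all }\eta\le\bar\eta_N.
$$

Convergence then follows from (1.7) and Proposition 1.4(2).

For $\gamma=1$, multiplying (1.4) by $m$ and summing gives

$$
\partial_t\rho+\operatorname{div}(u\rho)=\nu\Delta n.
$$

If $\rho$ also solved (1.2) on $[0,t_0]$, then $\rho-n$ would be harmonic, and hence constant in $x$, at each of these times. But $\partial_tf_2(0)=(\rho^0)^2$, and $\sum_{m\ge3}mf_m=O(t^2)$ by (3.3). Thus $(\rho-n)/t\to(\rho^0)^2$ as $t\to0$, and this limit is not constant. ∎

## References

[Ald99] D. Aldous. Deterministic and stochastic models for coalescence (aggregation and coagulation): a review of the mean-field theory for probabilists. *Bernoulli* 5 (1999).

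[BDJ24] D. Bresch, M. Duerinckx, P.-E. Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

[BJW23] D. Bresch, P.-E. Jabin, Z. Wang. Mean field limit and quantitative estimates with singular attractive kernels. *Duke Math. J.* 172 (2023).

[BLL12] A. Bertozzi, T. Laurent, F. Léger. Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions. *Math. Models Methods Appl. Sci.* 22 (2012).

[CCH14] J. A. Carrillo, Y.-P. Choi, M. Hauray. The derivation of swarming models: mean-field limit and Wasserstein distances. In *Collective Dynamics from Bacteria to Crowds*, Springer (2014).

[CRS02] P.-H. Chavanis, C. Rosier, C. Sire. Thermodynamics of self-gravitating systems. *Phys. Rev. E* 66 (2002).

[DJ26] M. Duerinckx, P.-E. Jabin. A duality method for mean-field limits with singular interactions: The 2D Vlasov–Poisson equation and fluctuations. arXiv:2608.04104.

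[FJ17] N. Fournier, B. Jourdain. Stochastic particle approximation of the Keller–Segel equation and two-dimensional generalization of Bessel processes. *Ann. Appl. Probab.* 27 (2017).

[Gir01] C. Giraud. Clustering in a self-gravitating one-dimensional gas at zero temperature. *J. Stat. Phys.* 105 (2001).

[HaS11] J. Haškovec, C. Schmeiser. Convergence of a stochastic particle approximation for measure solutions of the 2D Keller–Segel system. *Comm. Partial Differential Equations* 36 (2011).

[Hau09] M. Hauray. Wasserstein distances for vortices approximation of Euler-type equations. *Math. Models Methods Appl. Sci.* 19 (2009).

[HL17] H. Huang, J.-G. Liu. Error estimate of a random particle blob method for the Keller–Segel equation. *Math. Comp.* 86 (2017).

[HPZ18] N. Holden, Y. Peres, A. Zhai. Gravitational allocation on the sphere. *Proc. Natl. Acad. Sci. USA* 115 (2018).

[HR07] A. Hammond, F. Rezakhanlou. The kinetic limit of a system of coagulating Brownian particles. *Arch. Ration. Mech. Anal.* 185 (2007).

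[HS25] R. M. Höfer, R. Schubert. Propagation of chaos for first-order mean-field systems with non-attractive moderately singular interaction. arXiv:2509.14022.

[JW18] P.-E. Jabin, Z. Wang. Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels. *Invent. Math.* 214 (2018).

[Lan03] P. Langevin. Recombinaison et mobilités des ions dans les gaz. *Ann. Chim. Phys.* 28 (1903).

[LL26] L. Li, J.-G. Liu. On the propagation of chaos for three-dimensional Coulomb Brownian particles. arXiv:2611.04495.

[LN80] R. Lang, X.-X. Nguyen. Smoluchowski's theory of coagulation in colloids holds rigorously in the Boltzmann–Grad-limit. *Z. Wahrsch. Verw. Gebiete* 54 (1980).

[LP17] G. Last, M. Penrose. *Lectures on the Poisson Process*. Cambridge University Press (2017).

[NS26] Q. H. Nguyen, S. Serfaty. Singular mean-field limits via a multiscale mollification metric. arXiv:2607.10686.

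[NSV07] F. Nazarov, M. Sodin, A. Volberg. Transportation to random zeroes by the gradient flow. *Geom. Funct. Anal.* 17 (2007).

[Ser20] S. Serfaty. Mean field limit for Coulomb-type flows. *Duke Math. J.* 169 (2020).

[SP97] R. K. Sheth, J. Pitman. Coagulation and branching process models of gravitational clustering. *Mon. Not. R. Astron. Soc.* 289 (1997).
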